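\documentclass[10pt]{amsart}
\usepackage{amsmath, amssymb, amsthm, mathrsfs, enumitem}

\newtheorem{introthm}{Theorem}
\newtheorem{introcor}[introthm]{Corollary}
\newtheorem{introconj}[introthm]{Conjecture}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\Ot}{\mathcal{O}_2}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\Fix}{\operatorname{Fix}}

\title{A Noncommutative Brouwer Theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that Brouwer's fixed point theorem holds with coefficients in an arbitrary $C^*$-algebra. If $h(x)$ is a contraction built from a contractive variable $x$ and the elements of a $C^*$-probability space, then $x=h(x)$ has a solution in an extension of that space. No trace or finite-dimensional approximation is assumed. The method produces a simple $C^*$-algebra which contains $\Ot$ unitally and has infinite real rank, and so lies far outside the stable rank one/purely infinite dichotomy. We also show that full elements need not be dense in a properly infinite $C^*$-algebra, and that every unitary equation of exponent sum one is solvable over every $C^*$-algebra. The last statement contains Kervaire's conjecture on equations over groups.
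\end{abstract}

\maketitle

\section{Introduction}

Many simple $C^*$-algebras either have stable rank one or are purely infinite. Gould \cite{GOU}, completing work of Robert \cite{ROB}, proved this dichotomy for all selfless $C^*$-algebras. Selflessness is a statement about equations: whatever can be solved over $(A,\varphi)$ in the reduced free product $(A,\varphi)*(A,\varphi)$ can be solved approximately in $A$.

The known failures of the dichotomy also come from solving equations. Villadsen \cite{VIL} and R\o rdam \cite{ROR} use characteristic classes to show that certain sections must vanish somewhere, however they are perturbed. Such arguments need finite-dimensional fibres. A traceless algebra has none, and it has not been clear which equations over it can be solved in an extension. We show that the most basic topological existence theorem needs no finiteness at all.

Write $A\langle I\rangle$ for the universal unital $C^*$-algebra generated by $A$ and contractions $x_i$, $i\in I$. Its elements can be evaluated at any family of contractions in any unital extension of $A$.

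\begin{introthm}[Theorem \ref{brouwer2}]\label{brouwer}
Let $(A,\varphi)$ be a $C^*$-probability space and let $h_i\in A\langle I\rangle$, $i\in I$, be contractions. Then there are an embedding $(A,\varphi)\hookrightarrow(B,\psi)$ and contractions $b=(b_i)_{i\in I}$ in $B$ such that
\[b_i=h_i(b)\quad\text{for all }i\in I.\]
\end{introthm}

For $A=M_n$ and finite $I$ this is Brouwer's theorem, and the case of MF algebras follows by taking limits. For $A=\Ot$ there is reason to expect failure. The unit ball of an infinite-dimensional Banach space has Lipschitz self-maps without even approximate fixed points \cite{BS,LS}, and multiplication is not weakly continuous, so Schauder's theorem does not apply. The Borsuk--Ulam theorem does fail over $\Ot$: the odd map $(x_1,x_2)\mapsto s_1x_1+s_2x_2$ has no nontrivial zero in any extension.

Both sides of the dichotomy have real rank at most one \cite{BP,ZHA}. Villadsen's algebras have large real rank but are stably finite, and R\o rdam's infinite example has nonzero real rank \cite{ROR2}; see also \cite{MZ} for a recent infinite example. To our knowledge, no simple $C^*$-algebra with properly infinite unit was known to have real rank above one. Our method gives the extreme case, without characteristic classes.

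\begin{introthm}[Theorem \ref{simple2}]\label{simple}
There is a simple, separable, unital $C^*$-algebra which contains $\Ot$ unitally and has infinite real rank.
\end{introthm}

Without simplicity, proper infiniteness does not even allow one to perturb an element out of all proper ideals.

\begin{introcor}[Corollary \ref{full2}]\label{full}
The full elements of a separable, unital, properly infinite $C^*$-algebra need not be dense.
\end{introcor}

Combining Theorem \ref{brouwer} with the selfless dichotomy, we obtain selfless algebras in which no extension is needed.

\begin{introcor}[Corollary \ref{closed2}]\label{closed}
Every $C^*$-probability space with faithful GNS representation embeds in a selfless, purely infinite one $(B,\psi)$ such that every countable system $x_i=h_i(x)$ as above, with coefficients in $B$, has a solution in $B$.
\end{introcor}

Theorem \ref{brouwer} also solves unitary equations. Recall the following conjecture.

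\begin{introconj}[Kervaire]
If $G$ is a nontrivial group, then $G*\mathbb{Z}$ is not normally generated by one element.
\end{introconj}

Gerstenhaber and Rothaus \cite{GR} proved it for finite groups by computing a degree on $U(n)$, and Pestov \cite{PES} observed that their argument covers hyperlinear groups; see also \cite{KT}. Klyachko \cite{KLY} proved it for torsion-free groups. We extend the exponent sum one case of the Gerstenhaber--Rothaus theorem from matrix algebras to all $C^*$-algebras.

\begin{introthm}[Theorem \ref{unitary2}, Corollary \ref{kervaire}]\label{unitary}
Let $g_0,\dots,g_n$ be unitaries in a unital $C^*$-algebra $A$, and let $k_1,\dots,k_n$ be integers with sum $\pm1$. Then
\[g_0u^{k_1}g_1\cdots u^{k_n}g_n=1\]
has a unitary solution $u$ in an extension of $A$. In particular, Kervaire's conjecture holds.
\end{introthm}

We recall an announcement, among the 2026 OpenAI preprints, of a proof of Kervaire's conjecture using von Neumann traces. We have not been able to verify this, and we claim no priority for the statement about groups. Theorems \ref{brouwer} and \ref{unitary} apply to algebras with no trace.

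The proof of Theorem \ref{brouwer} has two steps. By compactness of the state space, it is enough to solve the equations on finitely many vectors, and for this the unknown operators may have finite rank. This leaves a fixed point problem for a tuple of vectors, which becomes linear once the state of the tuple is frozen. We then follow a continuum of self-consistent states, always selecting the state which comes closest to making the linear problem degenerate. That selection forces a uniform bound on the inverse, and the bound takes the place of a degree.

The extension in Theorem \ref{brouwer} need not be tracial when $\varphi$ is, and we do not know whether it can be chosen so. We also do not treat exponent sums other than $\pm1$.

\section{Main Results}

All $C^*$-algebras, embeddings and representations are unital, and inner products are linear in the first variable. A \textit{$C^*$-probability space} is a $C^*$-algebra together with a state, and embeddings of such spaces preserve the states.

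\begin{defn}\label{system}
Let $\mathcal{U}_I$ be the universal unital $C^*$-algebra generated by contractions $x_i$, $i\in I$, and let $A\langle I\rangle:=A*\mathcal{U}_I$ be the full unital free product. A \textit{polynomial} is an element of the $*$-algebra generated by $A$ and the $x_i$. If $A\subseteq B$ and $b=(b_i)_{i\in I}$ are contractions in $B$, we write $h\mapsto h(b)$ for the $*$-homomorphism $A\langle I\rangle\to B$ which fixes $A$ and sends $x_i$ to $b_i$.

A \textit{Brouwer system} over $A$ is a family $(h_i)_{i\in I}$ of contractions in $A\langle I\rangle$. A \textit{solution} is a family $b$ with $b_i=h_i(b)$ for all $i$.
\end{defn}

We next describe the maps on tuples of vectors for which we find fixed points.

\begin{defn}\label{field}
Fix a $C^*$-probability space $(A,\varphi)$ and $m\in\mathbb{N}$. A \textit{configuration} is a tuple $\gamma=(\pi,\xi,\eta_1,\dots,\eta_m)$, where $\pi$ is a representation of $A$ on a Hilbert space $K$, the vectors $\xi,\eta_j$ lie in $K$, and $\langle\pi(\cdot)\xi,\xi\rangle=\varphi$. Put $\eta_0:=\xi$.

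A \textit{coefficient} is a scalar function of $\gamma$ which is a continuous function of finitely many of the quantities $\langle\pi(a)\eta_j,\eta_k\rangle$, where $a\in A$ and $0\leq j,k\leq m$. A \textit{field} is an assignment
\[\gamma\longmapsto\sum_{l=1}^nf_l(\gamma)\,\pi(a_l)\eta_{j_l}\in K,\]
where the $f_l$ are coefficients, $a_l\in A$ and $0\leq j_l\leq m$. An \textit{$r$-perturbation} of $a\in A$ is an assignment $\gamma\mapsto\pi(a)+\sum_{t=1}^ru_tw_t^*$, where $u_t,w_t$ are fields and $uw^*$ is the operator $\zeta\mapsto\langle\zeta,w\rangle u$.
\end{defn}

The inner product of two fields is a coefficient. This gives the following two facts.
\begin{enumerate}[label=(F\arabic*)]
\item Perturbations map fields to fields. If $b$ is an $r$-perturbation of $a$ and $b'$ is an $r'$-perturbation of $a'$, then $b^*$ is an $r$-perturbation of $a^*$, while $b+b'$ and $bb'$ are $(r+r')$-perturbations of $a+a'$ and $aa'$.
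\item Suppose the columns of $U:\mathbb{C}^r\to K$ are fields. For continuous $g$ on $[0,\infty)$, the columns of $Ug(U^*U)$ are fields. Hence, if $f$ is continuous and vanishes near $0$, then $f(UU^*)=Ug(U^*U)U^*$, with $g(t)=f(t)/t$, is an $r$-perturbation of $0$.
\end{enumerate}

Our only topological input is the Kakutani--Fan--Glicksberg theorem \cite{FAN,GLI}. It states that a correspondence from a nonempty compact convex subset of a Hausdorff locally convex space to itself, with closed graph and nonempty convex values, has a fixed point. We use it through a form of the continuation principle of Browder and Mas-Colell \cite{BRO,MAS}. The short proof below follows the idea of \cite{SOL}.

\begin{lem}\label{continuation}
Let $S$ be a nonempty compact convex subset of a Hausdorff locally convex space. Let $Z$ be a correspondence from $S\times[0,1]$ to $S$ with closed graph and nonempty convex values, and put $\Fix:=\{(\omega,\lambda):\omega\in Z(\omega,\lambda)\}$. Suppose $\Omega$ is a relatively clopen subset of $\Fix$ containing every point of $\Fix$ with $\lambda=0$. Then $\Omega$ contains a point with $\lambda=1$.
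\end{lem}

\begin{proof}
The set $\Fix$ is compact, so there is a continuous $g:S\times[0,1]\to[0,1]$ equal to $1$ on $\Omega$ and to $0$ on $\Fix\setminus\Omega$. The correspondence $(\omega,\lambda)\mapsto Z(\omega,\lambda)\times\{g(\omega,\lambda)\}$ has a fixed point $(\omega,\lambda)$. This point lies in $\Fix$ and satisfies $\lambda=g(\omega,\lambda)$. If it were outside $\Omega$, then $\lambda=0$, contrary to the hypothesis. So it lies in $\Omega$, and $\lambda=1$.
\end{proof}

The next lemma is the heart of the paper.

\begin{lem}\label{vector}
Let $\Phi_1,\dots,\Phi_m$ be fields which are bounded uniformly over all configurations. Then there is a configuration $\gamma=(\pi,\xi,\eta_1,\dots,\eta_m)$ with $\eta_k=\Phi_k(\gamma)$ for $k=1,\dots,m$.
\end{lem}

\begin{proof}
Choose $M$ with $\sum_k\|\Phi_k(\gamma)\|^2\leq M$ for all $\gamma$, and put $\delta:=\frac{1}{2(1+M)}\leq\frac12$.

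\textit{Freezing the state.} Index the matrix units $e_{jk}$ of $M_{m+1}(A)$ by $0,\dots,m$, and let $e:=1-e_{00}$. Let $S$ be the set of states $\omega$ on $M_{m+1}(A)$ such that
\[\omega(ae_{00})=\varphi(a)\,\omega(e_{00})\quad\text{for all }a\in A.\]
It is convex and weak$^*$ compact, and it contains every state with $\omega(e)=1$. Put $s(\omega):=\omega(e_{00})$.

By the GNS construction, each $\omega\in S$ is the vector state of some $\zeta=(\zeta_0,\dots,\zeta_m)\in K^{m+1}$, for a representation $\pi$ of $A$ on $K$. If $s=s(\omega)>0$, then $\gamma_\omega:=(\pi,s^{-1/2}\zeta_0,\dots,s^{-1/2}\zeta_m)$ is a configuration, and for it
\[\langle\pi(a)\eta_j,\eta_k\rangle=\omega(ae_{kj})/s(\omega).\]
Thus every coefficient, evaluated at $\gamma_\omega$, is a continuous function of $\omega$ on $\{s>0\}$. Collecting terms in the fields $\Phi_k$, we obtain a norm continuous map $t:\{s>0\}\to M_{m,m+1}(A)$ such that
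\[\Phi_k(\gamma_\omega)=\sum_{j=0}^m\pi(t_{kj}(\omega))\eta_j.\]

Let $\chi:[0,1]\to[0,1]$ be continuous, equal to $0$ on $[0,\delta]$ and to $1$ on $[2\delta,1]$. Then $T(\omega):=\chi(s(\omega))t(\omega)$ extends by zero to a norm continuous map on $S$. Write $T=(T_0\ \ T_1)$, where $T_0$ is a column and $T_1\in M_m(A)$. For $\lambda\in[0,1]$ define
\[L(\omega,\lambda):=1-\lambda T_1(\omega),\qquad R(\omega,\lambda):=\big(-\lambda T_0(\omega)\ \ \ L(\omega,\lambda)\big)\in M_{m,m+1}(A),\]
and let $d(\omega,\lambda):=\omega\big(R(\omega,\lambda)^*R(\omega,\lambda)\big)$. The function $d$ is continuous. If $s=s(\omega)>0$, then
\begin{equation}\label{defect}
d(\omega,\lambda)=s\sum_{k=1}^m\|\eta_k-\lambda\chi(s)\Phi_k(\gamma_\omega)\|^2.
\end{equation}
If $s(\omega)\leq\delta$, then $T(\omega)=0$ and $d(\omega,\lambda)=1-s(\omega)\geq\frac12$. Hence
\begin{equation}\label{apriori}
d(\omega,\lambda)<\tfrac12\quad\Longrightarrow\quad s(\omega)>\delta.
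\end{equation}

\textit{The selection.} Fix $\kappa>2$ and put
\[Q(\omega,\lambda):=e-\kappa R(\omega,\lambda)^*R(\omega,\lambda).\]
Let $Z(\omega,\lambda)$ be the set of $\rho\in S$ which maximize $\rho(Q(\omega,\lambda))$. These sets are nonempty and convex. As $Q$ is norm continuous, $Z$ has closed graph. Define $\Fix$ as in Lemma \ref{continuation}, and let
\[\Omega:=\{(\omega,\lambda)\in\Fix:L(\omega,\lambda)\text{ is invertible}\}.\]
Then $\Omega$ is open in $\Fix$ and contains every point of $\Fix$ with $\lambda=0$.

Let $(\omega,\lambda)\in\Omega$, and drop it from the notation. The column $v:=\binom{1}{\lambda L^{-1}T_0}$ satisfies $Rv=0$. The state $\rho(y):=\varphi(v^*yv)/\varphi(v^*v)$ belongs to $S$, and $\rho(Q)=\rho(e)\geq0$. Since $\omega$ is a maximizer, $\omega(Q)\geq0$, and therefore
\begin{equation}\label{small}
d(\omega,\lambda)\leq1/\kappa.
\end{equation}
By \eqref{apriori}, $\omega(Q)\leq\omega(e)<1-\delta$. We now use maximality a second time, against all states with $\rho(e)=1$. It gives $1-\kappa L^*L\leq1-\delta$ in $M_m(A)$, so that
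\[\|L^{-1}\|\leq(\kappa/\delta)^{1/2}.\]
This bound holds throughout $\Omega$. A limit of invertible elements with uniformly bounded inverses is invertible, so $\Omega$ is also closed.

\textit{Conclusion.} By Lemma \ref{continuation} and \eqref{small}, there is $\omega\in S$ with $d(\omega,1)\leq1/\kappa$. As $\kappa$ was arbitrary and $S$ is compact, there is $\omega\in S$ with $d(\omega,1)=0$. By \eqref{apriori}, $s=s(\omega)>0$, and by \eqref{defect}, $\eta_k=\chi(s)\Phi_k(\gamma_\omega)$ for all $k$. Then
\[1/s=1+\sum_{k=1}^m\|\eta_k\|^2\leq1+M.\]
So $s\geq2\delta$ and $\chi(s)=1$, and $\gamma_\omega$ is the required configuration.
\end{proof}

Lemma \ref{vector} concerns finitely many vectors, while Theorem \ref{brouwer} asks for an identity of operators. The identity must hold on vectors which themselves depend on the unknown operators. We deal with this by including those vectors among the unknowns.

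\begin{thm}\label{brouwer2}
Let $(A,\varphi)$ be a $C^*$-probability space and $(h_i)_{i\in I}$ a Brouwer system over $A$. Then there is an embedding $(A,\varphi)\hookrightarrow(B,\psi)$ such that the system has a solution in $B$. If $\varphi$ has faithful GNS representation, then $\psi$ can be chosen to have one too.
\end{thm}

\begin{proof}
Fix a finite set $I_0\subseteq I$, polynomials $w_1,\dots,w_D$, and $\varepsilon>0$. For $i\in I_0$, choose a polynomial $p_i$ with $\|p_i\|\leq1$ and $\|p_i-h_i\|\leq\varepsilon$.

Consider configurations with $m=D(|I_0|+1)$. Arrange $\eta_1,\dots,\eta_m$ as the columns of operators $Y:\mathbb{C}^D\to K$ and $X_i:\mathbb{C}^D\to K$, $i\in I_0$. A configuration determines a representation $\sigma$ of $A\langle I\rangle$ on $K$ by
\[\sigma|_A=\pi,\qquad\sigma(x_i)=\frac{X_iY^*}{\max\{1,\|X_iY^*\|\}}\quad(i\in I_0),\qquad\sigma(x_i)=0\quad(i\notin I_0).\]
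The number $\|X_iY^*\|=\|(X_i^*X_i)^{1/2}(Y^*Y)^{1/2}\|$ is a coefficient. So each $\sigma(x_i)$ is a perturbation of $0$, and by (F1), $\sigma(p)$ maps fields to fields for every polynomial $p$.

Let $V:\mathbb{C}^D\to K$ have columns $\sigma(w_1)\xi,\dots,\sigma(w_D)\xi$. These are fields, of norm at most $\|w_1\|,\dots,\|w_D\|$. By (F2), the columns of $\sigma(p_i)V(V^*V+\varepsilon^2)^{-1}$ are fields as well, and they have norm at most $\frac{1}{2\varepsilon}$. Lemma \ref{vector} gives a configuration in which
\[Y=V\qquad\text{and}\qquad X_i=\sigma(p_i)V(V^*V+\varepsilon^2)^{-1}\quad(i\in I_0).\]

Put $P:=V(V^*V+\varepsilon^2)^{-1}V^*$, a positive contraction. Then $X_iY^*=\sigma(p_i)P$ is a contraction, so $\sigma(x_i)=\sigma(p_i)P$ for $i\in I_0$. Moreover,
\[\|(1-P)V\|=\varepsilon^2\|V(V^*V+\varepsilon^2)^{-1}\|\leq\varepsilon/2.\]
It follows that
\[\|\sigma\big((x_i-h_i)w_j\big)\xi\|\leq\varepsilon/2+\varepsilon\|w_j\|\qquad(i\in I_0,\ 1\leq j\leq D).\]

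The state $\langle\sigma(\cdot)\xi,\xi\rangle$ of $A\langle I\rangle$ extends $\varphi$. Let $I_0$ increase to $I$, let $\{w_1,\dots,w_D\}$ increase to the set of all polynomials, and let $\varepsilon\to0$. Any weak$^*$ cluster point $\psi$ of these states extends $\varphi$ and satisfies
\[\psi\big(w^*(x_i-h_i)^*(x_i-h_i)w\big)=0\]
for all $i\in I$ and all polynomials $w$. Polynomials are dense, so the GNS representation $\pi_\psi$ satisfies $\pi_\psi(x_i)=\pi_\psi(h_i)$ for all $i$.

The restriction of $\pi_\psi$ to $A$ contains $\pi_\varphi$. If $\pi_\varphi$ is faithful, take $B:=\pi_\psi(A\langle I\rangle)$ with its cyclic vector state. In general, carry out the construction for every state of $A$, let $B$ be the image of $A\langle I\rangle$ under the direct sum of the resulting representations, and use the vector state coming from $\varphi$.
\end{proof}

As in the classical setting, the theorem passes from balls to absolute retracts, and it yields roots of polynomials of odd degree.

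\begin{cor}
Let $A$ be a $C^*$-algebra.
\begin{enumerate}[label=(\roman*)]
\item Let $P$ be separable and projective in the unital category, and let $\Theta:P\to A*P$ be a unital $*$-homomorphism. Then there is a unital $*$-homomorphism $\rho:A*P\to B$, injective on $A$, such that $\rho\circ\Theta=\rho|_P$.
\item Let $p(x)$ be a self-adjoint noncommutative polynomial of degree at most $2n$ in a self-adjoint variable, with coefficients in $A$. Then $x^{2n+1}=p(x)$ has a self-adjoint solution in an extension of $A$.
\end{enumerate}
\end{cor}

\begin{proof}
For $(i)$, choose a surjection $q:\mathcal{U}_{\mathbb{N}}\to P$ and a unital right inverse $\iota$. Solve the system $h_i:=(\mathrm{id}*\iota)\Theta q(x_i)$, and let $\sigma:A\langle\mathbb{N}\rangle\to B$ be evaluation at the solution. Put $\rho:=\sigma\circ(\mathrm{id}*\iota)$. Then $\sigma=\rho\Theta q$ on $\mathcal{U}_{\mathbb{N}}$, and composing with $\iota$ gives $\rho|_P=\rho\Theta$.

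For $(ii)$, the element $h:=r^{-1}p(r\re x)^{1/(2n+1)}$ is a self-adjoint contraction when $r$ is large. If $b=h(b)$, then $rb$ is a solution.
\end{proof}

\section{The Dichotomy}

Recall that $A$ has real rank less than $n$ if the self-adjoint $n$-tuples $(a_l)$ with $\sum_la_l^2$ invertible are dense among all self-adjoint $n$-tuples \cite{BP}. An element is \textit{full} if it lies in no proper closed ideal.

\begin{cor}\label{full2}
For every nonzero $C^*$-algebra $A$, no element of $A\langle\{1\}\rangle$ within distance $1$ of $x_1$ is full. In particular, the full elements of the properly infinite algebra $\Ot\langle\{1\}\rangle$ are not dense.
\end{cor}

\begin{proof}
If $\|x_1-a\|\leq1$, then evaluation at a solution of $x_1=x_1-a$ is a unital $*$-homomorphism into a nonzero algebra which sends $a$ to $0$.
\end{proof}

The zeros in this proof occur in proper quotients, which a simple algebra does not have. For real rank, however, we only need a zero on one vector. That can be reached by perturbations of bounded rank, and such perturbations can be made to respect the relations which force simplicity.

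\begin{thm}\label{simple2}
There is a simple, separable, unital $C^*$-algebra which contains $\Ot$ unitally and has infinite real rank.
\end{thm}

\begin{proof}
\textit{The algebra.} Let $F$ be the universal $C^*$-algebra generated by $\Ot$ and contractions $x_l$ and $y_{ij}$, where $l,i,j\in\mathbb{N}$. Choose a sequence of polynomials $(p_i)$, dense in $F$, such that $p_i$ involves no $y_{i'j}$ with $i'\geq i$.

We attach a number $\ell$ to each variable, starting with $\ell(x_l):=6$. Suppose $\ell$ is defined on the variables occurring in $p_i$. By (F1), there is an integer $r_i\geq1$ such that replacing each of these variables by an $\ell$-perturbation changes $p_i^*p_i$ by an $r_i$-perturbation. It depends only on $p_i$ and the values of $\ell$. Choose a positive integer $N_i\geq r_i\|p_i\|^2$, and put
\[\ell(y_{ij}):=2N_ir_i,\qquad\theta_i:=\frac{1}{N_i}\sum_{j=1}^{N_i}y_{ij}^*p_i^*p_iy_{ij}.\]

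Let $A_0:=F$. Call $k$ \textit{active} if the image of $p_k$ in $A_{k-1}$ has norm greater than $2$. In that case let $A_k$ be the quotient of $A_{k-1}$ by the relation $\theta_k\geq1$, and otherwise let $A_k:=A_{k-1}$. Let $A$ be the quotient of $F$ by the relations $\theta_k\geq1$ for all active $k$.

Suppose $J$ is a nonzero closed ideal of $A$. Choose $a\in J$ of norm $3$, and $p_k$ whose image in $A$ is within $\frac12$ of $a$. Then $k$ is active, and in $A/J$ we have $1\leq\theta_k\leq\frac14$. Hence $J=A$. So $A$ is simple provided it is nonzero, which will follow from the last step.

\textit{A background representation.} We claim that for each $k$ there is a representation $\sigma_0$ of $F$ on a separable Hilbert space $H$ which factors through $A_k$ and has the following property. For each active $i\leq k$, there is an infinite-dimensional closed subspace $H_i$ such that
\begin{itemize}
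\item $H_i$ is invariant under $b_i:=\sigma_0(p_i^*p_i)$, and $b_i\geq4$ on $H_i$;
\item $H_i$ is orthogonal to the range of $\sigma_0(y_{ij})$ for $j\leq N_i$.
\end{itemize}
This is clear for $k=0$, and there is nothing to do at an inactive step. At an active step $k$, replace the previous $\sigma_0$ by the direct sum of infinitely many copies of itself and of a faithful separable representation of $A_{k-1}$. The old subspaces $H_i$ are kept in the first summand. The spectral subspace of $b_k$ for $[4,\infty)$ is now the orthogonal sum of two infinite-dimensional $b_k$-invariant subspaces $H_k$ and $H_k'$. Redefine $\sigma_0(y_{kj})$, for $j\leq N_k$, to be an isometry of $H$ into $H_k'$. These variables occur neither in $p_1,\dots,p_k$ nor in the earlier relations, and now $\sigma_0(\theta_k)\geq4$. This proves the claim.

For each active $i\leq k$, choose isometries $v_{i1},\dots,v_{iN_i}\in\mathscr{B}(H)$ with mutually orthogonal ranges contained in $H_i$.

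\textit{Perturbing the background.} Fix $n,k\in\mathbb{N}$ and $\varepsilon>0$. Let $\alpha,\beta:[0,\infty)\to[0,1]$ be continuous, with $\alpha^2+\beta^2=1$, $\alpha=1$ near $0$, and $\alpha=0$ on $[\varepsilon^2,\infty)$. If $U$ has $r$ columns which are fields, put
\[C_U:=\alpha(UU^*),\qquad S_U:=\beta(UU^*).\]
By (F2), these are $r$-perturbations of $1$ and $0$. Since $1-\beta\leq\alpha$, we also have $\|(1-S_U)U\|\leq\|C_UU\|\leq\varepsilon$.

Consider configurations $(\pi,\xi,\eta_1,\dots,\eta_n)$ over $\mathscr{B}(H)$, equipped with any state. To each we attach a representation $\sigma$ of $F$. It agrees with $\pi\sigma_0$ on $\Ot$ and on all variables not modified below, and it sends each variable to an $\ell$-perturbation of its value under $\sigma_0$.

For $l\leq n$, take $U:=(\xi,\eta_l)$ and put
\[z_l:=\frac{\eta_l\xi^*+\xi\eta_l^*-\re\langle\eta_l,\xi\rangle\,\xi\xi^*}{\max\{1,3\|\eta_l\|\}},\qquad\sigma(x_l):=C_U\,\pi\sigma_0(x_l)\,C_U+S_Uz_lS_U.\]
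As $z_l$ is a self-adjoint contraction and $C_U^2+S_U^2=1$, the operator $\sigma(x_l)$ is a contraction. It is a $6$-perturbation of $\sigma_0(x_l)$. If $\|\eta_l\|\leq\frac13$ and $\langle\eta_l,\xi\rangle$ is real, then $z_l\xi=\eta_l$, and so
\begin{equation}\label{root}
\|\sigma(\re x_l)\xi-\eta_l\|\leq3\varepsilon.
\end{equation}

Next we treat the active indices $i\leq k$ in increasing order. Write $b:=\pi(b_i)$, $y_j:=\pi\sigma_0(y_{ij})$ and $v_j:=\pi(v_{ij})$. By construction,
\[v_j^*y_j=0,\qquad v_j^*by_j=0,\qquad v_j^*bv_j\geq4,\qquad\frac{1}{N_i}\sum_jy_j^*by_j\geq1.\]
The operator $\sigma(p_i^*p_i)$ is already defined. It equals $b+E$, where $E=\sum_{t=1}^{r_i}u_tw_t^*$ for fields $u_t,w_t$. Since $b$ and $b+E$ are positive and of norm at most $\|p_i\|^2$, the operator $E$ is self-adjoint and $\|E\|\leq\|p_i\|^2$. Let $U$ have the $N_ir_i$ columns $\|u_t\|\,y_j^*w_t$, and define
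\[\sigma(y_{ij}):=y_jC_U+v_jS_U\qquad(j\leq N_i).\]
This is a contraction, because $v_j^*y_j=0$, and it is a $2N_ir_i$-perturbation of $\sigma_0(y_{ij})$.

The choice of $U$ gives $\|Ey_jC_U\|\leq r_i\varepsilon$. For a unit vector $\zeta$, the vectors $v_j\zeta$ are orthonormal, so $\|\sum_jv_j^*Ev_j\|$ is at most the trace norm of $E$. The latter is at most $r_i\|p_i\|^2\leq N_i$. Expanding $\sigma(\theta_i)$, we find
\begin{equation}\label{relation}
\sigma(\theta_i)\geq C_U^2+4S_U^2-S_U^2-3r_i\varepsilon\geq1-3r_i\varepsilon.
\end{equation}

\textit{The real rank.} Let $h_1,\dots,h_n\in F$ be self-adjoint polynomials of norm at most $\frac13$. By (F1), the vectors $\sigma(h_l)\xi$ are fields, and they are uniformly bounded. Lemma \ref{vector} gives a configuration with $\eta_l=\sigma(h_l)\xi$ for all $l\leq n$. In it, $\|\eta_l\|\leq\frac13$ and $\langle\eta_l,\xi\rangle$ is real, so \eqref{root} gives
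\[\|\sigma(\re x_l-h_l)\xi\|\leq3\varepsilon\qquad(l\leq n).\]

Take $\varepsilon=1/k$, let $k\to\infty$, and let $\psi$ be a weak$^*$ cluster point of the states $\langle\sigma(\cdot)\xi,\xi\rangle$. By \eqref{relation}, $\psi(w^*(\theta_i-1)w)\geq0$ for all $w\in F$ and all active $i$. So the GNS representation of $\psi$ factors through $A$. In particular $A\neq0$, and $A$ contains $\Ot$ unitally. Moreover, $\psi$ vanishes on $\sum_{l\leq n}(\re x_l-h_l)^2$, so this element is not invertible in $A$.

Self-adjoint elements of $A$ lift to $F$ with the same norm, and the non-invertible elements form a closed set. Hence $\sum_la_l^2$ is non-invertible whenever $a_l\in A$ are self-adjoint and $\|a_l-\re x_l\|\leq\frac13$. Thus $A$ has real rank at least $n$, for every $n$.
\end{proof}

We return to the selfless side of the dichotomy, and use three known facts. If $(A,\varphi)$ is nontracial with faithful GNS representation, then its infinite reduced free power is selfless \cite[2.2]{ROB}. Direct limits of selfless spaces are selfless \cite[4.1]{ROB}. A selfless space with nontracial state is simple and purely infinite \cite[Theorem 2]{GOU}.

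\begin{cor}\label{closed2}
Every $C^*$-probability space $(A,\varphi)$ with faithful GNS representation embeds in a selfless, purely infinite $(B,\psi)$ such that every countable Brouwer system over $B$ has a solution in $B$.
\end{cor}

\begin{proof}
We construct an increasing chain $(B_\mu,\psi_\mu)_{\mu<\omega_1}$ of spaces with faithful GNS representations. Let $B_0:=A\otimes M_2$, and let $\psi_0$ be the product of $\varphi$ with a pure state. Then $\psi_0$, and so every $\psi_\mu$, is nontracial.

Given $B_\mu$, combine all countable Brouwer systems over it into one system, using disjoint sets of variables. Solve this system by Theorem \ref{brouwer2}, and let $B_{\mu+1}$ be the infinite reduced free power of the resulting space. At limit ordinals take direct limits. These have faithful GNS representations, since a nonzero ideal of a direct limit meets some stage.

Let $B$ be the union of the chain. It is the direct limit of the selfless spaces $B_{\mu+1}$, so it is selfless and purely infinite. A countable Brouwer system over $B$ lies in the image of $B_\mu\langle\mathbb{N}\rangle$ for some $\mu<\omega_1$. Contractions lift to contractions, so the system has a solution in $B_{\mu+1}$.
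\end{proof}

\section{Equations over Groups}

Unitary groups are not balls, but null-homotopic maps into them extend over balls. Let $u_1,\dots,u_k$ be the generators of the free group $\mathbb{F}_k$, and let $C^*(\mathbb{F}_k)$ be its full $C^*$-algebra.

\begin{thm}\label{unitary2}
Let $A$ be a $C^*$-algebra.
\begin{enumerate}[label=(\roman*)]
\item Let $w_1,\dots,w_k$ be unitaries in $A*C^*(\mathbb{F}_k)$, with $w_i$ homotopic to $u_i$ in the unitary group. Then there are unitaries $b=(b_1,\dots,b_k)$ in an extension of $A$ such that $w_i(b)=1$ for all $i$.
\item If $g_0,\dots,g_n\in A$ are unitaries and $k_1,\dots,k_n$ are integers with sum $\pm1$, then $g_0u^{k_1}g_1\cdots u^{k_n}g_n=1$ has a unitary solution in an extension of $A$.
\end{enumerate}
\end{thm}

\begin{proof}
For $(i)$, let $q:A\langle\{1,\dots,k\}\rangle\to A*C^*(\mathbb{F}_k)$ be the surjection which fixes $A$ and sends $x_i$ to $u_i$. The unitary $u_iw_i^*$ is homotopic to $1$. It is therefore a finite product of exponentials of skew-adjoint elements, and lifts along $q$ to a unitary $h_i$. Let $b$ be a solution of the Brouwer system $(h_i)$, given by Theorem \ref{brouwer2}. Each $b_i=h_i(b)$ is unitary, so evaluation at $b$ factors through $q$. Hence $b_i=b_iw_i(b)^*$, that is, $w_i(b)=1$.

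For $(ii)$, we may invert the equation and so assume that the sum is $1$. We may also replace $A$ by some $\mathscr{B}(H)$ containing it. The unitary group of $\mathscr{B}(H)$ is path connected in norm. Moving each $g_j$ to $1$ gives a homotopy from the left side of the equation to $u$, and $(i)$ applies.
\end{proof}

\begin{cor}\label{kervaire}
Let $G$ be any group, and let $w\in G*\langle u\rangle$ have exponent sum $\pm1$ in $u$. Then the natural map $G\to(G*\langle u\rangle)/\langle\!\langle w\rangle\!\rangle$ is injective. Consequently, if $G$ is nontrivial, then $G*\mathbb{Z}$ is not normally generated by one element.
\end{cor}

\begin{proof}
Embed $G$ in the unitary group of $A:=\mathscr{B}(\ell^2G)$ by the regular representation. By Theorem \ref{unitary2}, there is a unitary $b$ in an extension $B$ of $A$ with $w(b)=1$. Sending $u$ to $b$ defines a homomorphism from $(G*\langle u\rangle)/\langle\!\langle w\rangle\!\rangle$ to the unitary group of $B$ which is injective on $G$. This proves the first claim.

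If instead the exponent sum of $w$ is $d\neq\pm1$, then $(G*\langle u\rangle)/\langle\!\langle w\rangle\!\rangle$ maps onto the nontrivial group $\mathbb{Z}/d\mathbb{Z}$. The second claim follows.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BS} Y. Benyamini and Y. Sternfeld, \textit{Spheres in infinite-dimensional normed spaces are Lipschitz contractible}, Proc. Amer. Math. Soc. \textbf{88} (1983).

\bibitem{BRO} F. E. Browder, \textit{On continuity of fixed points under deformations of continuous mappings}, Summa Brasil. Math. \textbf{4} (1960).

\bibitem{BP} L. G. Brown and G. K. Pedersen, \textit{$C^*$-algebras of real rank zero}, J. Funct. Anal. \textbf{99} (1991).

\bibitem{FAN} K. Fan, \textit{Fixed-point and minimax theorems in locally convex topological linear spaces}, Proc. Nat. Acad. Sci. U.S.A. \textbf{38} (1952).

\bibitem{GR} M. Gerstenhaber and O. S. Rothaus, \textit{The solution of sets of equations in groups}, Proc. Nat. Acad. Sci. U.S.A. \textbf{48} (1962).

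\bibitem{GLI} I. L. Glicksberg, \textit{A further generalization of the Kakutani fixed point theorem, with application to Nash equilibrium points}, Proc. Amer. Math. Soc. \textbf{3} (1952).

\bibitem{GOU} M. Gould, \textit{The selfless dichotomy}, arXiv:2606.09654.

\bibitem{KLY} A. A. Klyachko, \textit{A funny property of sphere and equations over groups}, Comm. Algebra \textbf{21} (1993).

\bibitem{KT} A. Klyachko and A. Thom, \textit{New topological methods to solve equations over groups}, Algebr. Geom. Topol. \textbf{17} (2017).

\bibitem{LS} P. K. Lin and Y. Sternfeld, \textit{Convex sets with the Lipschitz fixed point property are compact}, Proc. Amer. Math. Soc. \textbf{93} (1985).

\bibitem{MZ} X. Ma and Y. Zheng, \textit{Infinite projections and failure of pure infiniteness in simple nuclear $C^*$-algebras}, arXiv:2611.21234.

\bibitem{MAS} A. Mas-Colell, \textit{A note on a theorem of F. Browder}, Math. Programming \textbf{6} (1974).

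\bibitem{PES} V. G. Pestov, \textit{Hyperlinear and sofic groups: a brief guide}, Bull. Symbolic Logic \textbf{14} (2008).

\bibitem{ROB} L. Robert, \textit{Selfless $C^*$-algebras}, Adv. Math. (2025).

\bibitem{ROR} M. R\o rdam, \textit{A simple $C^*$-algebra with a finite and an infinite projection}, Acta Math. \textbf{191} (2003).

\bibitem{ROR2} M. R\o rdam, \textit{The real rank of certain simple $C^*$-algebras}, in: Advances in Operator Algebras and Mathematical Physics, Theta, Bucharest, 2005.

\bibitem{SOL} E. Solan and O. N. Solan, \textit{Browder's theorem through Brouwer's fixed point theorem}, Amer. Math. Monthly \textbf{130} (2023).

\bibitem{VIL} J. Villadsen, \textit{On the stable rank of simple $C^*$-algebras}, J. Amer. Math. Soc. \textbf{12} (1999).

\bibitem{ZHA} S. Zhang, \textit{A property of purely infinite simple $C^*$-algebras}, Proc. Amer. Math. Soc. \textbf{109} (1990).

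\end{thebibliography}

\end{document}
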